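\documentclass[a4paper,11pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumitem}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\title{Motivic decomposition theorem for good moduli morphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fC}{\mathfrak{C}}
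\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\fW}{\mathfrak{W}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\BC}{\mathrm{BC}}
\newcommand{\DM}{\mathrm{DM}}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\begin{abstract}
Kinjo showed that good moduli space morphisms satisfy base change for constructible sheaves and preserve the purity of Hodge modules. We prove base change in the stable motivic homotopy category over any field. In characteristic zero we determine exactly the coefficient rings for which these morphisms preserve the purity of motives. The answer is a valuative criterion. It always holds over $\bQ$, and it holds over $\bZ$ for moduli of sheaves and of quiver representations.
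\end{abstract}

\maketitle

\section{Main results}

We fix a field $k$. Stacks are Artin stacks of finite type over $k$ with quasi-compact separated diagonal. The letter $\fX$ is reserved for a stack with affine diagonal which has a good moduli space $h\colon\fX\to X$. For a point $x\in X$, not necessarily closed, $\cG_x\to\Spec k(x)$ is the residual gerbe of the unique closed point of the fibre $\fX_x$.

\subsection*{Base change theorem}

Let $D$ be a motivic coefficient system on $k$-schemes of finite type, that is, a stable presentable six-functor formalism with localization, $\bA^1$-invariance and Poincar\'e duality. We assume that each $D(S)$ is compactly generated and that $*$-pullbacks preserve compact objects. The main example is the stable motivic homotopy category $\SH$. We extend $D$ to stacks by taking the limit over smooth charts. The six operations then exist for all morphisms \cite{Kha,DH}.

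For morphisms $f\colon\fY\to\fS$ and $t\colon\fT\to\fS$, with base changes $f'$ and $t'$, there are two exchange maps:
\begin{equation}\label{eq:ex}
f'_!t'^!\longrightarrow t^!f_!,\qquad t^*f_*\longrightarrow f'_*t'^*.
\end{equation}
The first is the Verdier dual form of the second, and it is the one suited to objects with no finiteness condition. We say that $f$ \emph{satisfies the base change theorem in $D$} if the first map is invertible for every $t$, and if the same holds for every base change of $f$.

\subsection*{Weight preservation}

Let $k$ have characteristic zero and let $\Lambda$ be a commutative ring. We write $\DM$ for the coefficient system of Voevodsky motives with $\Lambda$-coefficients \cite{CD}, and $\tw a=(a)[2a]$. A \emph{Chow motive} over an algebraic space $S$ is a summand of a finite sum of objects $v_*\Lambda_V\tw a$, where $V$ is smooth over $k$ and $v\colon V\to S$ is proper.

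We use Bondarko's weights \cite{Bon,BI}. A motive $N$ on $S$ has \emph{weights $\geq0$} if $\Hom(P,N[i])=0$ for all Chow motives $P$ and all $i>0$. It has \emph{weights $\leq0$} if $\Hom(N,N'[1])=0$ for all $N'$ of weights $\geq0$. It is \emph{pure} (of weight $0$) if both conditions hold. The shift $[1]$ raises weights by one. On a stack, weights and constructibility are tested on smooth charts. We say that $h$ \emph{preserves weights over $\Lambda$} if $h_*$ sends pure constructible motives to pure motives.

We set
\[
\sB_n=\bigoplus_\lambda\Lambda\tw{|\lambda|},\qquad \sH_n=\bigoplus_\lambda\Lambda\tw{-|\lambda|},
\]
where $\lambda$ runs over the partitions with at most $n$ parts. These are the homological and the cohomological motive of $B\GL_n$.

\subsection*{Main theorems}

\begin{thm}\label{thm:BC}
\leavevmode
\begin{enumerate}[label={\upshape(\arabic*)}]
\item Over any field, $h$ satisfies the base change theorem in every $D$ as above.
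\item In characteristic zero, for any $\Lambda$, any $t\colon\fT\to X$ and any constructible $F\in\DM(\fX)$, the map $t^*h_*F\to h'_*t'^*F$ is invertible.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:W}
In characteristic zero, the following are equivalent.
\begin{enumerate}[label={\upshape(\alph*)}]
\item\label{a} The morphism $h$ preserves weights over $\Lambda$.
\item\label{b} For every pure constructible $F\in\DM(\fX)$, there are an integer $n$ and a Chow motive $P$ over $X$ such that $h_*F$ is a direct summand of $P\otimes\sH_n$.
\item\label{c} Let $p$ be any prime not invertible in $\Lambda$, and let $R$ be a discrete valuation ring essentially of finite type over $k$. Given $\Spec R\to X$ and a lift to $\fX$ of its generic point, the lift extends over some extension of discrete valuation rings $R\subset R'$ whose ramification index and residue degree are finite and prime to $p$.
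\item\label{d} Let $p$ be any prime not invertible in $\Lambda$. Let $x\in X$, let $L$ be a field over $k(x)$, and let $\xi\in\cG_x(L)$. Then every homomorphism $\mu_{p^{a_1}}\times\dots\times\mu_{p^{a_r}}\to\Aut(\xi)$ factors through a split torus over some finite extension of $L$ of degree prime to $p$.
\end{enumerate}
In particular, \ref{a} and \ref{b} always hold for $\Lambda=\bQ$.
\end{thm}

The closest earlier result is \cite[Theorem 1.1]{Kin}. There Kinjo proves, over $\bC$ and with rational coefficients, base change for constructible sheaves and weight preservation for mixed Hodge modules. The case of quiver representations is due to Davison and Meinhardt \cite[\S4.1]{DM}. The theorems above lift both statements to motives and to arbitrary coefficients. Base change needs no condition on the stabilizers, whereas purity needs exactly \ref{d}.

On the motivic side, rational motives of smooth proper Deligne--Mumford stacks were studied in \cite{Cho}, and a Chow weight structure on quotient stacks was constructed in \cite{AC}. Condition \ref{c} should be compared with the valuative criterion of \cite{BIS}, which allows root stacks of any order. We do not claim a splitting of $h_*F$ by perverse degree. For motives this is conjectural even for smooth projective varieties.

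\subsection*{Strategy of the proof}

For base change we follow Kinjo's idea of approximating $\fX\times B\bG_m$ by semistable loci in vector bundles. Adding a flag bundle makes the stabilizers finite and diagonalizable in one step. Finite stabilizers still require an argument, because $D$ need not satisfy \'etale descent. We treat them by a contraction principle.

These finite stabilizers can have order divisible by $p$ even when \ref{d} holds, so approximation does not give integral purity. We first reduce to the gerbes $\cG_x$. Condition \ref{d} then shows that the approximating stack is, locally and up to a cover of degree prime to $p$, birational to the product of a variety with $[\overline G/G]$. Here $\overline G$ is a toroidal compactification of a reductive group. The stack $[\overline G/G]$ is pure over $\bZ$. Blow-ups only add terms with a positive Tate twist, so we can conclude by induction on the twist. For the converse, purity gives a motivic section over a discrete valuation ring, and a degree count turns it into a lift.

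\section{Morphisms satisfying the base change theorem}

We often give a morphism and its base changes the same name. A family of morphisms with a common target is \emph{completely decomposed} if every field-valued point of the target lifts to a member of the family. Every stack has a completely decomposed smooth atlas \cite{DH}.

\begin{lem}\label{lem:cd}
If $\{g_\alpha\colon\fY_\alpha\to\fY\}$ is completely decomposed, then the functors $g_\alpha^!$ are jointly conservative. Hence the images of the $g_{\alpha!}$ generate $D(\fY)$ under colimits.
\end{lem}

\begin{proof}
By spreading out and noetherian induction, each smooth chart of $\fY$ has a finite stratification in which every stratum lifts to some $\fY_\alpha$. By localization, an object whose $!$-restrictions to all strata vanish is zero.
\end{proof}

The next lemma is a form of an argument of Morel and Voevodsky \cite[\S4.2]{MV}.

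\begin{lem}\label{lem:approx}
Let $\cE$ be a vector bundle on $\fY$, and let $\cU_m\subset\cE^{\oplus m}$ be open substacks with projections $p_m\colon\cU_m\to\fY$. Assume that $\cU_{m+l}$ contains $\cU_m\times_\fY\cE^{\oplus l}$ and $\cE^{\oplus l}\times_\fY\cU_m$, and that some $p_n$ is completely decomposed. Then
\[
\colim_m p_{m!}p_m^!F\xrightarrow{\ \sim\ }F\qquad(F\in D(\fY)),
\]
where the transition maps are induced by $u\mapsto(u,0)$.
\end{lem}

\begin{proof}
After pulling back along $p_n$, we may assume that $p_n$ has a section $s$. Let $K_m$ be the fibre of $p_{m!}p_m^!F\to F$. It is a direct summand of $p_{m!}p_m^!F$ for $m\geq n$. The homotopies $(u,ts)$ and $(tu,s)$ connect the transition map $\cU_m\to\cU_{m+n}$ to a map factoring through $\fY$. So $K_m\to K_{m+n}$ is zero, and $\colim K_m=0$.
\end{proof}

We also need Springer's contraction principle (cf.\ \cite{Bra}), whose proof works in any $D$.

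\begin{lem}\label{lem:contr}
Let $r\colon Y\to S$ be a morphism of schemes with a section $\iota$. Suppose that the multiplicative monoid $\bA^1$ acts on $Y$ over $S$, with $0$ acting as $\iota r$. If $F\in D(Y)$ is pulled back from $[Y/\bG_m]$ and $\iota^!F=0$, then $r_!F=0$.
\end{lem}

\begin{proof}
Let $a,q\colon\bA^1\times Y\to Y$ be the action and the projection, and let $j$ be the inclusion of $\bG_m\times Y$. The $!$-restriction of $a^!F$ to $0\times Y$ vanishes. By equivariance, $a^!F\cong j_*j^!q^!F$, which is the cone of $0_*F\to q^!F$. Homotopy invariance gives $q_!a^!F=0$, hence $r_!a_!a^!F=r_!q_!a^!F=0$. Since $a$ has a section, $F$ is a retract of $a_!a^!F$.
\end{proof}

Let $\BC$ be the class of morphisms satisfying the base change theorem in $D$. Exchange maps are compatible with composition, and they are invertible for smooth $t$ by Poincar\'e duality. On affine charts, any $t$ is a closed immersion followed by a smooth map. By localization, $f\colon\fY\to\fS$ therefore lies in $\BC$ if and only if
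\begin{equation}\label{eq:van}
i^!f_!j_*=0
\end{equation}
after base change to any scheme $S\to\fS$, for any closed immersion $i$ into $S$ with open complement $j$. The functor $i^!f_!j_*$ preserves colimits, by our compactness assumption on $D$.

\begin{prop}\label{prop:BC}
\leavevmode
\begin{enumerate}[label={\upshape(BC\arabic*)}]
\item\label{BC1} $\BC$ contains the proper representable morphisms. It is stable under composition and base change, and membership is Nisnevich local on the target.
\item\label{BC2} If $g$ is completely decomposed and $g,fg\in\BC$, then $f\in\BC$.
\item\label{BC3} In the situation of Lemma \ref{lem:approx}, if $fp_m\in\BC$ for all $m$, then $f\in\BC$.
\item\label{BC4} If $A$ is a diagonalizable group, then $BA\to\Spec k$ is in $\BC$.
\end{enumerate}
\end{prop}

\begin{proof}
Property \ref{BC1} follows from proper base change and the remarks above. In \ref{BC2} we have $j_*g_!\cong g_!j_*$, so $i^!f_!j_*$ kills the image of $g_!$, and Lemma \ref{lem:cd} applies. In \ref{BC3} we have
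\[
i^!f_!j_*F=\colim_m i^!(fp_m)_!j_*p_m^!F=0.
\]

For \ref{BC4} it suffices to treat $\bG_m$ and $\mu_d$. The case of $\bG_m$ follows from \ref{BC3} with $\cU_m=\bP^{m-1}$. Now let $F\in D(B\mu_d\times S)$ satisfy $i^!F=0$, and let $q\colon B\mu_d\to B\bG_m$ be the natural map. By the case of $\bG_m$, it is enough to prove $i^!q_!F=0$. After pullback to $S$, the map $q$ becomes the projection $\pi\colon\bG_m\times S\to S$. The object $F$ becomes an object $\widetilde F$ which is equivariant for the action of weight $d$.

Let $u\colon\bG_m\times S\to\bP^1\times S$ be the inclusion. Let $E_0$ be the extension of $\widetilde F$ by $*$ at $0$ and by $!$ at $\infty$, and let $E_\infty$ be the opposite extension. There is a triangle
\[
u_!\widetilde F\to E_0\oplus E_\infty\to u_*\widetilde F.
\]
The direct images of $E_0$ and $E_\infty$ on $S$ vanish by Lemma \ref{lem:contr}, applied to the action and to its inverse. Hence $\pi_!\widetilde F[1]\cong\pi_*\widetilde F$. Finally $i^!\pi_*\widetilde F=\pi_*i^!\widetilde F=0$.
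\end{proof}

\section{Key technical lemma}

Suppose that $\fX=[Y/\GL_n]$ with $Y$ and $X$ affine, and let $\cV$ be the tautological bundle of rank $n$. Let $B\subset\GL_n$ be the upper triangular group. We set
\[
\fF=[Y/B]\times B\bG_m,\qquad \cE=(\cV\oplus\cO)\otimes\tau,
\]
where $\tau$ is the tautological line bundle on $B\bG_m$. The following lemma replaces \cite[Lemma 3.1]{Kin}. The use of a flag variety to remove strictly semistable points is analogous to the shift desingularization of \cite{MS}.

\begin{lem}\label{lem:key}
There are open substacks $\cU_m\subset\cE^{\oplus m}$ over $\fF$ which satisfy the hypotheses of Lemma \ref{lem:approx} and have the following properties.
\begin{enumerate}[label={\upshape(\roman*)}]
\item $\cU_m$ misses the zero section. It contains the $m$-tuples whose components span each of $\cV\otimes\tau$ and $\tau$.
\item $\cU_m$ has a good moduli space $Z_m$ which is projective over $X$.
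\item Over an affine neighbourhood of any $z\in Z_m$, we have $\cU_m=[Q/A]$ with $A$ finite diagonalizable and $Q$ affine. The scheme $Q$ has a single point over $z$. This point is fixed by $A$ and has residue field $k(z)$.
\end{enumerate}
\end{lem}

\begin{proof}
Write $\cE^{\oplus m}=[(Y\times E^m)/(B\times\bG_m)]$, where $E=k^n\oplus k$, and let $T\subset B\times\bG_m$ be the diagonal torus. A point of $E^m$ consists of an $n\times m$ matrix and an extra row. The entries of the extra row are semi-invariants of some weight $\varpi_0$. For $1\le i\le n$, the $i\times i$ minors in the last $i$ rows of the matrix are semi-invariants of some weight $\varpi_i$. The characters $\varpi_0,\dots,\varpi_n$ do not depend on $m$, and they form a basis of $X^*(T)$.

Embed $Y$ in a representation of $\GL_n$. Let $\Omega$ be the set of $T$-weights of this representation and of $E$. Choose $\chi=\sum a_i\varpi_i$, with all $a_i>0$, outside the finitely many proper subspaces of $X^*(T)_\bQ$ spanned by subsets of $\Omega$. Let $\cU_m$ be the locus where some semi-invariant of weight $d\chi$, $d>0$, does not vanish. Semi-invariants pull back along the projections $E^{m+l}\to E^m$, which gives the inclusions required in Lemma \ref{lem:approx}. Products of the minors and entries above give the second half of (i), so $p_n$ is completely decomposed. The first half holds because $\chi$ is positive on $\bG_m$.

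The line bundle defined by $\chi$ is ample on the fibres of the flag bundle $[Y/B]\to\fX$. So the non-vanishing locus of each semi-invariant of weight $d\chi$ is affine over $\fX\times B\bG_m$, hence cohomologically affine. Thus $\cU_m$ has as good moduli space the $\mathrm{Proj}$ of the ring of these semi-invariants \cite[\S11]{Alp}. This ring is finitely generated, being a ring of invariants for $\GL_n\times\bG_m$. Its degree zero part is $\cO(X)$, since $\bG_m$ scales $E^m$. This proves (ii).

Take a geometric point of $\cU_m$ which is closed in its fibre over $Z_m$. Its stabilizer is a linearly reductive subgroup of $B\times\bG_m$. It therefore meets the unipotent radical trivially and embeds in $T$. Suppose it is infinite. After moving the point by $B$, it contains a non-trivial subtorus of $T$. The weights of the non-zero coordinates of the point then span a proper subspace. The subtorus annihilated by this subspace fixes the point, so it is annihilated by $\chi$. This contradicts the choice of $\chi$.

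Non-closed points of a fibre have stabilizers of smaller dimension, so there are none. Hence all stabilizers of $\cU_m$ are finite and embed in $T$. The $T$-torsor classified by $\cU_m\to BT$ is thus an algebraic space. Over an affine neighbourhood of $z$ it is cohomologically affine, so it is an affine scheme $\Spec R$ by Serre's criterion.

The geometric fibre of $\Spec R$ over $z$ is a single orbit $T/A$ with $A$ finite. A graded piece $R_\alpha$ vanishes on this orbit exactly when $\alpha\notin X^*(T/A)$. After shrinking the neighbourhood, we find homogeneous units of $R$ whose degrees form a basis of $X^*(T/A)$. They define an equivariant map $\Spec R\to T/A$. Its fibre $Q$ over the identity satisfies $[\Spec R/T]=[Q/A]$. Functions on $Q$ of non-zero $A$-weight vanish at all points over $z$, which gives the rest of (iii).
\end{proof}

\section{Proof of Theorem \ref{thm:BC}}

\subsection{Arbitrary coefficient systems}

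\begin{proof}[Proof of Theorem \ref{thm:BC}(1)]
By \cite[Theorem 6.1]{AHR}, Nisnevich locally on $X$ we have $\fX=[Y/\GL_n]$ with $Y$ and $X$ affine. By \ref{BC1} we may assume this. The map $\fF\to\fX$ is completely decomposed, and it lies in $\BC$ by \ref{BC1} and \ref{BC4}. By \ref{BC2} and \ref{BC3}, it remains to treat $\cU_m\to Z_m\to X$. The second map is projective. Locally on $Z_m$, the first is a finite morphism $[Q/A]\to Z_m\times BA$ followed by the projection to $Z_m$. We conclude by \ref{BC1} and \ref{BC4}.
\end{proof}

\subsection{Constructible motives}

From now on $k$ has characteristic zero and $D=\DM$. We write $\omega$ for the dualizing object and $\bD$ for Verdier duality. For $y\colon\fY\to\Spec L$ we put $M(\fY)=y_!y^!\Lambda$. Resolution of singularities and principalization are functorial for smooth maps \cite{Kol}, so they apply to stacks. We use the following standard facts.

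\begin{enumerate}[label={(M\arabic*)}]
\item\label{M1} On an algebraic space, the constructible motives are the compact ones. They are stable under the six operations, and $\bD$ is an involution on them. They carry a bounded weight structure, reversed by $\bD$, whose heart consists of the Chow motives. The functors $t^*,t_!$ preserve weights $\leq0$, and $t_*,t^!$ preserve weights $\geq0$. All this is compatible with extension of the ground field. See \cite{CD,BI} for schemes. The case of algebraic spaces follows in the same way, using stratification by schemes, Nagata compactification \cite{CLO} and resolution.

\item\label{M2} For a point $x$ of an algebraic space, let $x^!N$ be the generic fibre of the $!$-restriction of $N$ to $\overline{\{x\}}$. If $C$ is constructible and $\Hom(x^*C,x^!N)=0$ for all $x$, then $\Hom(C,N)=0$. This follows from continuity, localization and noetherian induction. In particular, $N$ has weights $\geq0$ if all $x^!N$ do.

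\item\label{M3} For constructible $C,C'$ on an algebraic space, $\Hom(C',C\tw a)=0$ when $|a|\gg0$. Indeed, pushing $\underline{\Hom}(C',C)$ forward to $k$ reduces this to the vanishing of $H^{j,a}(V,\Lambda)$, for smooth $V$, when $a<0$ or $j>a+\dim V$ \cite{MVW}.

\item\label{M4} Call a motive over a field \emph{connective} if it is built by colimits and extensions from objects $M(V)(a)[a]$ with $V$ smooth and $a\in\bZ$. By resolution, $M(V)$ is connective for every scheme $V$. If $N$ is connective, then $\Hom(\Lambda\tw m,N[i])=0$ for $i>m$. For a smooth variety $V$, the module $\Hom(\Lambda,M(V))$ is generated by the classes of closed points. See \cite{Deg,MVW}.
\end{enumerate}

By \ref{M2} and duality, weight bounds for constructible motives are Nisnevich local. On a stack they can thus be tested on one completely decomposed atlas. It follows that pullbacks, representable direct images and $\bD$ preserve constructibility on stacks, with the weight estimates of \ref{M1}.

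By \ref{M3}, for constructible $C$ the direct sums $C\otimes\sB_n$ and $C\otimes\sH_n$ are also direct products. So they are reflexive for $\bD$, and $\bD(C\otimes\sB_n)=\bD C\otimes\sH_n$. For $\pr\colon S\times B\GL_n\to S$, the Chern classes give isomorphisms
\begin{equation}\label{eq:BGL}
\pr_!\pr^!C\cong C\otimes\sB_n,\qquad \pr_*\pr^*C\cong C\otimes\sH_n,
\end{equation}
compatible with pullback in $S$.

\begin{lem}\label{lem:BGL}
Let $S$ be an algebraic space and let $F$ be a constructible motive on $S\times B\GL_n$. Suppose that its pullback $F_0$ to $S$ has weights in $[a,b]$. Then $F$ is an iterated extension of objects $\pr^*P_w[w]$, $a\le w\le b$, where the $P_w$ are Chow motives over $S$.
\end{lem}

\begin{proof}
Choose a triangle $P[a]\to F_0\to F_0'$ with $P$ a Chow motive and $F_0'$ of weights in $[a+1,b]$. If $a=b$, take $F_0'=0$. Pullback to $S$ is conservative. By induction on $b-a$, it therefore suffices to lift the first arrow to a map $\pr^*P[a]\to F$.

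Apply Lemma \ref{lem:approx} to the spanning tuples in the tautological bundle. The resulting open substacks are $S\times\mathrm{Gr}(n,m)$, and
\[
\Map(\pr^*P[a],F)=\lim_{m\geq n}\Map_{S\times\mathrm{Gr}(n,m)}(P[a],F).
\]
The first term is $\Map(P[a],F_0)$. The complement of $\mathrm{Gr}(n,m)$ in $\mathrm{Gr}(n,m+1)$ is a union of cells $\bA^d$ on which the tautological bundle is trivial. So the fibre of each transition map is an iterated extension of spectra $\Map(P[a],F_0\tw{-d})$. These have $\pi_{-1}=0$ for weight reasons. Hence the transition maps are surjective on $\pi_0$, and the lift exists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:BC}(2)]
Good moduli spaces are stable under base change. As for \eqref{eq:van}, it thus suffices to prove $i^*h_*j_!F=0$ for constructible $F$. We may assume $\fX=[Y/\GL_n]$, and write $h=\pr\circ g$ with $g\colon\fX\to X\times B\GL_n$ representable. By Lemma \ref{lem:BGL} and \eqref{eq:BGL}, $\pr_*$ commutes with $i^*$ on constructible motives. Using part (1) for $\pr$ and for $h$, we obtain
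\[
i^*h_*j_!F=\pr_*i^*g_*j_!F=\bD(\pr_!i^!g_!j_*\bD F)=\bD(i^!h_!j_*\bD F)=0.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{thm:W}: sufficiency}

We prove that \ref{a} and \ref{b} are equivalent, and that \ref{d} implies them.

\subsection{The upper bound on weights}

\begin{lem}\label{lem:upper}
Let $f\colon\fY\to S$ be a morphism from a stack with affine stabilizers to an algebraic space. Let $F$ be constructible of weights $\leq0$. Then $f_!F$ is obtained by finitely many extensions and retracts from objects $P[-b]\otimes\sB_n$, with $P$ a Chow motive and $b\geq0$. In particular, $f_!F$ is reflexive and has weights $\leq0$.
\end{lem}

\begin{proof}
The stack $\fY$ is stratified by quotients of algebraic spaces by general linear groups \cite[Proposition 3.5.9]{Kre}. By localization we may assume that $f$ factors through a representable map $g\colon\fY\to S\times B\GL_n$. Now apply Lemma \ref{lem:BGL} to $g_!F$ and use \eqref{eq:BGL}.
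\end{proof}

\begin{prop}\label{prop:dual}
Each of \ref{a} and \ref{b} is equivalent to the following condition:
\begin{equation}\label{eq:lower}
h_!F\text{ has weights }\geq0\text{ for every pure constructible }F.
\end{equation}
If it holds, each such $h_!F$ is a summand of some $P\otimes\sB_n$ with $P$ a Chow motive.
\end{prop}

\begin{proof}
Assume \eqref{eq:lower}. The summands of the objects $P\otimes\sB_n$ form an additive category $\mathcal H$ of pure motives. So $\mathcal H$ is the heart of a weight structure on the thick subcategory it generates \cite[Theorem 4.3.2]{Bon}. By Lemma \ref{lem:upper}, there is a triangle $N'\to h_!F\to N''$ with $N'$ of weights $\leq-1$ and $N''\in\mathcal H$. The first arrow vanishes by \eqref{eq:lower}, so $h_!F\in\mathcal H$. Since $h_*\bD F=\bD h_!F$, this gives \ref{b}, which implies \ref{a}. Finally, reflexivity gives $h_!F=\bD h_*\bD F$, and $\bD$ sends weights $\leq0$ to weights $\geq0$. So \ref{a} implies \eqref{eq:lower}.
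\end{proof}

\subsection{Reduction to gerbes}

Let $\cG$ be a gerbe over a field $K$, and let $F\in\DM(\cG)$. For an extension $L/K$ and a morphism $b\colon\fY\to\cG_L$, with structure map $y\colon\fY\to\Spec L$, we put
\[
M(\fY;F)=y_!b^!F_L\in\DM(L).
\]

\begin{prop}\label{prop:stalk}
Let $F\in\DM(\fX)$ and $x\in X$. Let $F_x$ be the $!$-restriction to $\cG_x$ of $x^!F\in\DM(\fX_x)$. Then $x^!h_!F\cong M(\cG_x;F_x)$.
\end{prop}

\begin{proof}
By Theorem \ref{thm:BC} we may assume $X=\Spec k$ and $\fX=[Y/\GL_n]$. Write $\cG_x=[O/\GL_n]$, and let $j$ be the inclusion of its complement. We must show $h_!j_*j^*F=0$.

For a cocharacter $\lambda$ of the diagonal torus, let $P_\lambda$ be the associated parabolic subgroup and $L_\lambda$ its Levi subgroup. Let $Y_\lambda\subset Y$ be the closed $P_\lambda$-stable subscheme of points whose limit under $\lambda$ exists and lies in $O$. Every orbit closure in $Y$ meets $O$. By Kempf's theorem \cite[\S4]{Kem}, a point of $Y$ over a field $L$ is therefore driven into $O$ by a cocharacter defined over $L$. Hence the proper representable morphisms $g_\lambda\colon[Y_\lambda/P_\lambda]\to\fX$ form a completely decomposed family.

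By Lemma \ref{lem:cd} we may assume $F=g_{\lambda*}F'$. Then $j_*j^*F=g_{\lambda*}E$, where $E$ has zero $!$-restriction to $Y_\lambda\cap O$. The map $\beta\colon[Y_\lambda/L_\lambda]\to[Y_\lambda/P_\lambda]$ is an affine space bundle, so $E=\beta_!\beta^!E$. Let $r\colon[Y_\lambda/L_\lambda]\to[O^\lambda/L_\lambda]$ be the limit map. Lemma \ref{lem:contr}, applied over the atlas $O^\lambda$, gives $r_!\beta^!E=0$.
\end{proof}

\subsection{Toroidal compactifications}

The next lemma holds with no condition on $\Lambda$.

\begin{lem}\label{lem:tor}
A connected reductive group $G$ over a field $L$ of characteristic zero has a smooth projective equivariant compactification $\overline G$ with the following property. If $F\in\DM(BG)$ is constructible of weights $\geq0$, then $M([\overline G/G];F)$ has weights $\geq0$. Here $G$ acts by right translation.
\end{lem}

\begin{proof}
Take a projective $G\times G$-equivariant compactification which maps to the wonderful compactification of the adjoint group. Resolve it equivariantly, so that the boundary is a strict normal crossings divisor $\bigcup D_i$. Over $\overline L$ the result $\overline G$ is a smooth toroidal embedding.

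We recall the structure of its orbits (\cite[\S6.2]{BK}, \cite[\S2.1]{Bri}). They are the connected components of the boundary strata. Each has a point with stabilizer
\[
(R_uP\times R_uP^-)\rtimes\bigl(\mathrm{diag}(P\cap P^-)\cdot(1\times C)\bigr).
\]
Here $P,P^-$ are opposite parabolic subgroups, and $C$ is a central torus of $P\cap P^-$. The characters of $C$ on the normal lines to the boundary components through the point form a basis of $X^*(C)$. So the quotient of this orbit by $1\times G$ is a gerbe over $G/P$ with stabilizers $R_uP^-\rtimes C$.

Let $\fS_I\subset[\overline G/G]$ be the stratum of points lying on $D_i$ exactly for $i\in I$. By Galois descent, $\fS_I$ is a gerbe over a smooth projective $L$-scheme $V_I$. The line bundles $\cO(D_i)$, $i\in I$, define a gerbe
\[
\gamma\colon\fS_I\to V_I\times B\bG_m^I
\]
with connected unipotent stabilizers. Such gerbes are neutral over fields of characteristic zero, by d\'evissage to vector groups. So $\gamma$ has a section $s$ Nisnevich locally on any chart of its target. This section is smooth, and it is Nisnevich locally an affine space bundle. Thus $\gamma_!=\gamma_!s_!s^!=s^!$ locally, and $\gamma_!$ preserves weights $\geq0$.

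By Lemma \ref{lem:approx}, the $!$-direct image from $V_I\times B\bG_m^I$ to $\Spec L$ is a filtered colimit of direct images from the projective schemes $V_I\times(\bP^m)^I$. So it also preserves weights $\geq0$. Hence $M(\fS_I;F)$ has weights $\geq0$. Finally, $\fS_I$ and $[\overline G/G]$ are both smooth over $BG$. By localization, $M([\overline G/G];F)$ is therefore an iterated extension of the $M(\fS_I;F)\tw{|I|}$.
\end{proof}

\subsection{Induction on the Tate twist}

Let $\phi\colon\fV'\to\fV$ be a projective morphism of smooth irreducible stacks over $\cG_L$, and write $F_\fV$ for the $!$-pullback of $F_L$. A morphism from a smooth stack to $\cG_L$ is smooth, so $F_\fV$ is a Tate twist of the $*$-pullback. The projection formula then gives two rules.
\begin{enumerate}[label={(R\arabic*)}]
\item\label{R1} If $\phi$ is generically finite of degree invertible in $\Lambda$, then $F_\fV$ is a summand of $\phi_*F_{\fV'}$. Indeed, $\Lambda\to\phi_*\Lambda=\phi_*\phi^!\Lambda\to\Lambda$ is multiplication by the degree on every chart.
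\item\label{R2} If $\phi$ blows up a smooth centre $\fC$ of codimension $c$, then $\phi_*F_{\fV'}\cong F_\fV\oplus\bigoplus_{a=1}^{c-1}F_\fC\tw a$.
\end{enumerate}

\begin{prop}\label{prop:gerbe}
Assume \ref{d}, and let $\cG=\cG_x$. If $F\in\DM(\cG)$ is constructible of weights $\geq0$, then $M(\cG;F)$ has weights $\geq0$.
\end{prop}

\begin{proof}
We must show that certain modules of maps from compact objects vanish. This can be checked after localizing $\Lambda$ at maximal ideals. We may thus assume that at most one prime $p$ is not invertible in $\Lambda$. If there is none, every integer counts as prime to $p$ below, and $p$-groups are trivial.

Call $N\in\DM(L)$ \emph{$\nu$-positive} if $\Hom(\Lambda\tw m,N[i])=0$ for all $m\leq\nu$ and $i>0$. Motives of weights $\geq0$ are $\nu$-positive for all $\nu$. If $N$ is $(\nu-1)$-positive, then $N\tw a$ is $\nu$-positive for $a\geq1$. Put $K=k(x)$. We prove the following statement for every $\nu\in\bZ$:
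\begin{itemize}
\item[$(\ast_\nu)$] $M(\fY;F)$ is $\nu$-positive for every finitely generated extension $L/K$ and every projective morphism $\fY\to\cG_L$.
\end{itemize}
The proposition follows on taking $\fY=V\times\cG$ with $V$ smooth and projective over $K$.

\smallskip\noindent
\emph{Step 0: the case $\nu\ll0$.}
Write $\cG=[O/\GL_n]$ with $O$ affine. The $!$-pullback of $F$ to $O$ is a retract of an iterated extension of finitely many objects $v_{j*}\omega_{V_j}(a_j)[b_j]$, with $v_j\colon V_j\to O$ proper. Choose $c\geq\max_j(a_j-b_j)$. For a scheme $T\to O_L$, the motive $M(T;F)$ is built in the same way from the $M(T\times_OV_j)(a_j)[b_j]$. So $M(T;F)[c]$ is connective. By descent along $O\to\cG$, each $M(\fY;F)$ is a colimit of such $M(T;F)$. Now \ref{M4} gives $(\ast_\nu)$ for $\nu\leq-c$.

\smallskip\noindent
\emph{Step 1: reduction to a closed fibre.}
Assume $(\ast_{\nu-1})$, and let $g\colon\fY\to\cG_L$ be projective. The motive $F'=g_*g^!F_L$ is constructible of weights $\geq0$. By proper base change it satisfies $(\ast_{\nu-1})$ over extensions of $L$. We must show that $M(\cG_L;F')$ is $\nu$-positive.

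Apply Lemma \ref{lem:key} to $\cG_L$, and put $\cU=\cU_n$ and $Z=Z_n$. Then $Z$ is projective over $L$. By (i), $\cU$ is a dense open substack of the fibre product $\fP$ of a flag bundle and a projective bundle over $\cG_L$. Its generic stabilizer is trivial, so $\cU\to Z$ is birational. Let $\fW\supset\cU$ be a resolution of the closure of $\cU$ in $\fP\times Z$. By the projective bundle formula and \ref{R1}, $M(\cG_L;F')$ is a summand of $M(\fW;F')$.

Let $N$ be the $!$-direct image of $F'_\fW$ on $Z$. Since $Z$ is proper,
\[
\Hom(\Lambda\tw m,M(\fW;F')[i])=\Hom(\Lambda_Z\tw m,N[i]).
\]
The map $\fW\to Z\times\cG_L\to Z$ is in $\BC$. For $z\in Z$ with closure of dimension $d$, we therefore have
\[
z^!N=M(\fW_z;F')\tw d.
\]
By \ref{M2} it suffices to show that all these motives are $\nu$-positive. For $d>0$ this follows from $(\ast_{\nu-1})$. So let $z$ be a closed point.

\smallskip\noindent
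\emph{Step 2: trivializing the generic torsor near $z$.}
Write $\cU=[Q/A]$ near $z$ as in Lemma \ref{lem:key}(iii), with fixed point $y\in Q$. The map $BA_{k(z)}\to\cG_L$ gives an object $\xi$ and a homomorphism $\rho\colon A\to\Aut(\xi)$. Let $A_p$ be the $p$-part of $A$. By \ref{d}, $\rho|_{A_p}$ factors through a split torus over an extension $L'/k(z)$ of degree prime to $p$. By transfer, $\nu$-positivity of $M(\fW_z;F')$ can be checked over $L'$. Extending scalars from $L$ to $L'$, we may assume that $z$ is rational, that $\cG_L=BG$ with $G=\Aut(\xi)$ reductive, and that $\rho|_{A_p}$ factors through a split torus.

There are two $G$-torsors on $[Q/A]$: the torsor $\cT$ given by $\cU\to BG$, and the one induced from $Q$ by $\rho$. Their isomorphisms form a smooth affine $A$-scheme over $Q$, with an $A$-fixed rational point $u$ above $y$. Cut this scheme by $A$-eigenfunctions vanishing at $u$ whose differentials form a basis of the relative cotangent space. We get an affine $A$-scheme $Q'$ which is \'etale over $Q$ at $u$. Then $Z'=Q'/A\to Z$ is \'etale at the image of $u$, as one sees by taking invariants in completed local rings. After shrinking $Z'$, we may assume that $Q'$ is smooth and connected, and that $Z'\to Z$ is \'etale with a single point over $z$. This point is rational.

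Let $S\to Q'/A_p$ be a projective resolution. The action of $A$ is generically free, so $S\to Z'$ is generically finite of degree $[A:A_p]$. A dense open $S^\circ\subset S$ is open in $[Q'/A_p]$, and hence maps to $\cU$. On $S^\circ$ the torsor $\cT$ is induced from an $A_p$-torsor, hence from a torsor under a split torus. By Hilbert's Theorem 90, it is trivial after shrinking $S^\circ$.

\smallskip\noindent
\emph{Step 3: comparison with a toroidal compactification.}
Let $\overline{G^\circ}$ be given by Lemma \ref{lem:tor}, and set
\[
\fV=S\times[\overline{G^\circ}/G^\circ].
\]
This stack is smooth, and it is projective over $Z'\times BG$. It contains $S^\circ$ as a dense open substack, on which the map to $BG$ classifies the trivial torsor. So Step 2 gives a rational map $\fV\dashrightarrow\fW\times_ZZ'$ over $Z'\times BG$. By equivariant elimination of indeterminacy \cite{RY,Kol}, there is a sequence of blow-ups $\fV'\to\fV$ in smooth centres after which it becomes a morphism
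\[
\phi\colon\fV'\to\fW\times_ZZ'.
\]
This morphism is projective and generically finite of degree $[A:A_p]$, which is prime to $p$.

Apply \ref{R1} to $\phi$ and \ref{R2} to the blow-ups. Then take $!$-restrictions to the fibres over $z$ and $!$-direct images to $\Spec L$. We find that $M(\fW_z;F')$ is a summand of
\[
M(\fV_z;F')\oplus\bigoplus_j M(\fC_{j,z};F')\tw{a_j},\qquad a_j\geq1,
\]
where the $\fC_j$ are centres of the blow-ups. Each $\fC_{j,z}$ is projective over $BG$, so the twisted terms are $\nu$-positive by $(\ast_{\nu-1})$. The first term equals $M([\overline{G^\circ}/G^\circ];q_*q^!F')$, where $q\colon S_z\times BG\to BG$ is the projection. Since $S_z$ is projective, $q_*q^!F'$ is constructible of weights $\geq0$. So the first term has weights $\geq0$ by Lemma \ref{lem:tor}. This proves $(\ast_\nu)$.
\end{proof}

If $F$ is constructible of weights $\geq0$ on $\fX$, then so is each $F_x$. By \ref{M2} and Propositions \ref{prop:stalk} and \ref{prop:gerbe}, condition \ref{d} implies \eqref{eq:lower}. Hence it implies \ref{a} and \ref{b}.

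\section{Proof of Theorem \ref{thm:W}: necessity}

\subsection{From weights to valuation rings}

\begin{proof}[Proof of \ref{a}$\Rightarrow$\ref{c}]
We first claim that, for every proper representable $\fY\to\fX$, the $!$-direct image of $\omega_\fY$ on $X$ has weights $\geq0$. For smooth $\fY$ this is \eqref{eq:lower}. In general we may assume $\fY$ reduced. Take a resolution $\widetilde\fY\to\fY$ which is an isomorphism outside a nowhere dense closed substack $\fC$, with preimage $\widetilde\fC$. Omitting direct images, $\omega_\fY$ is the cone of $\omega_{\widetilde\fC}\to\omega_{\widetilde\fY}\oplus\omega_\fC$. The claim follows by induction on the dimension over a fixed atlas of $\fX$.

Now spread out the data in \ref{c}. We get a smooth connected affine variety $S$ over $X$, a smooth irreducible principal divisor $\Delta\subset S$ with generic point $\delta$ and $\cO_{S,\delta}=R$, and a lift $\xi\colon U=S\setminus\Delta\to\fX$. Choose a compactification $S\subset\overline S$ which is proper over $X$. The morphism $U\to\fX\times_X\overline S$ is affine, because $\fX$ has affine diagonal. Its algebra is generated by a coherent subsheaf, so it has a projective compactification. After resolving, we obtain a smooth stack $\fW$, projective over $\fX\times_X\overline S$, which contains $U$ as a dense open substack.

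Let $N$ be the $!$-direct image of $\omega_\fW$ on $\overline S$. For $v\colon V\to\overline S$ proper, Theorem \ref{thm:BC} gives
\[
\Hom(v_*\Lambda_V\tw a,N[i])=\Hom\bigl(\Lambda_X\tw a,(\fW_V\to X)_!\,\omega_{\fW_V}[i]\bigr).
\]
This vanishes for $i>0$ by the claim. So $N$, and hence $N|_S$, has weights $\geq0$.

Let $j\colon U\to S$ be the inclusion. The open immersion $U\subset\fW$ gives a map $j_!\omega_U\to N|_S$. The cone of $j_!\omega_U\to\omega_S$ is the Chow motive $\Lambda_\Delta\tw{\dim S}$. So this map extends to $\omega_S\to N|_S$. The extension is a section of the counit $N|_S\to\omega_S$, because it is one over $U$ and $\mathrm{End}(\omega_S)=\Lambda$.

We may replace $S$ by a Nisnevich neighbourhood of $\delta$. We may thus assume that $\fW_S$ is the quotient of a quasi-projective scheme by $\GL_n$. Apply Lemma \ref{lem:approx} to the spanning tuples in the tautological bundle, and use the compactness of $\omega_S$. We get a smooth variety $W$, smooth over $\fW_S$ of some relative dimension $e$, such that the counit $\phi_!\omega_W\to\omega_S$ of $\phi\colon W\to S$ has a section. Taking the $*$-restriction to $\delta$ gives a surjection
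\[
\mathrm{tr}\colon\Hom(\Lambda,\phi_{\delta!}\Lambda\tw e)\longrightarrow\Lambda.
\]

The fibre $W_\delta$ has pure dimension $e$ over $k(\delta)$. Let $W^\circ\subset W$ be the preimage of $U\subset\fW$. Choose a smooth dense open $V\subset(W_\delta)_{\mathrm{red}}$ which avoids the components of $W\setminus W^\circ$ not contained in $\phi^{-1}(\Delta)$. By \ref{M4}, smooth strata of dimension less than $e$ contribute nothing to the source of $\mathrm{tr}$. This source is thus a quotient of $\Hom(\Lambda,M(V))$. Hence it is generated by the classes $[v]$ of closed points $v\in V$.

Given $v$, choose regular parameters $s,x_1,\dots,x_e$ of $\cO_{W,v}$ such that $s$ defines $V$. Put $R'=\cO_{W,v}/(x_1,\dots,x_e)$. This is a discrete valuation ring over $R$ with residue field $k(v)$. Let $m$ be its ramification index. Its generic point lies in $W^\circ$, so $\Spec R'\to\fX$ is a lift extending $\xi$.

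It remains to compute $\mathrm{tr}[v]$. After a further Nisnevich localization, $\Spec R'$ spreads out to a smooth scheme $C\to W$, with $\pi\colon C\to S$ finite flat and with $v$ as its only point over $\delta$. The composite
\[
\omega_S\to\pi_*\omega_C\to\phi_!\omega_W\to\omega_S
\]
is multiplication by $\deg\pi$. Since $C$ is transversal to $V$, the first two arrows restrict at $\delta$ to $[v]$. Therefore $\mathrm{tr}[v]=m\,[k(v):k(\delta)]$. These integers generate the unit ideal of $\Lambda$, so one of them is prime to $p$.
\end{proof}

\subsection{From valuation rings to stabilizers}

We test finite abelian subgroups on torsors over iterated Laurent series fields, as in \cite{GR}. Let $H$ be a connected reductive group over a field $L$ of characteristic zero. We use two facts from Bruhat--Tits theory (see \cite{Guo,Pra}).
\begin{enumerate}[label={(T\arabic*)}]
\item\label{T1} An $H$-torsor over $L[[t]]$ which is trivial over $L((t))$ is trivial.
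\item\label{T2} If $H$ is anisotropic, then $H(L((t)))=H(L[[t]])$. In particular, $H$ remains anisotropic over $L((t))$.
\end{enumerate}

\begin{proof}[Proof of \ref{c}$\Rightarrow$\ref{d}]
Let $G=\Aut(\xi)$ and $\rho\colon A=\prod_{i=1}^r\mu_{q_i}\to G$, where the $q_i$ are powers of $p$. These data descend to a finitely generated field, so we may assume that $L$ is finitely generated over $k$. The stack $BG$ is closed in $\fX\times_X\Spec L$. So \ref{c} holds for $BG\to\Spec L$. Put $E_r=L((t_1))\cdots((t_r))$, with its valuation of rank $r$.

\smallskip\noindent
\emph{Claim.} Let $\cT$ be a $G$-torsor over an extension $K/L(t_1,\dots,t_r)$ of finite degree prime to $p$. Then $K$ embeds in an extension $E'/E_r$ of finite degree prime to $p$ over which $\cT$ comes from the residue field $L'$ of $E'$.

We argue by induction on $r$, the case $r=0$ being trivial. Choose a place of $K$ over $t_r=0$ whose local degree is prime to $p$. Apply \ref{c} and complete. Then $\cT$ extends over a ring $K_1[[u]]$, where $t_r=cu^e$ with $c\in K_1$, and both $e$ and $[K_1:L(t_1,\dots,t_{r-1})]$ are prime to $p$. By Hensel's lemma, the extended torsor comes from $K_1$. The induction hypothesis gives $K_1\subset E'_{r-1}$, and $E'=E'_{r-1}((u))$ proves the claim.

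\smallskip
Apply the claim to the torsor $\cT$ induced by $\rho$ from the $A$-torsor $\{s_i^{q_i}=t_i\}$. The degree $[L':L]$ and the ramification index of $E'/E_r$ are prime to $p$. Hence the monomials $\prod s_i^{a_i}$, $0\le a_i<q_i$, have distinct values modulo the value group of $E'$. It follows that
\[
\widetilde E=E'[s_1,\dots,s_r]/(s_i^{q_i}-t_i)
\]
is a field with residue field $L'$. It also follows that $A$ acts on the spectrum of its valuation ring $\widetilde\cO$ and fixes the closed point. As a finite extension of $E_r$, the field $\widetilde E$ is an iterated Laurent series field over $L'$.

If a $G$-torsor over $L'$ has an $\widetilde E$-point, then the component containing this point is a $G^\circ$-torsor. By repeated use of \ref{T1}, that component has an $L'$-point. Since $\cT$ is trivial over $\widetilde E$, it is therefore trivial over $E'$. A trivialization is an $A$-equivariant map $g\colon\Spec\widetilde E\to G_{L'}$, where $A$ acts by left translation through $\rho$. After a right translation by an $L'$-point, $g$ lands in $H=G^\circ_{L'}$. Equivariance then forces $\rho(A)\subset H$.

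Let $P\subset H$ be a minimal parabolic subgroup, let $S\subset P$ be a maximal split torus, and put $N=R_uP\rtimes S$. Then $H/N\to H/P$ is a torsor under the anisotropic reductive group $P/N$, and $H/P$ is proper. By \ref{T1} and \ref{T2}, applied one variable at a time, every $\widetilde E$-point of $H/N$ extends to $\widetilde\cO$. The extension of $gN$ is $A$-equivariant, because $H/N$ is separated. So its closed point is an $A$-fixed $L'$-point of $H/N$. This point lifts to $H(L')$, since $N$ is split solvable. Hence $\rho(A)$ is conjugate over $L'$ into $N$. A diagonalizable subgroup of $N$ is conjugate into $S$, so $\rho$ factors through a split torus over $L'$.
\end{proof}

This completes the proof of Theorem \ref{thm:W}.

\section{Applications}

\subsection{Purity of motives of moduli stacks}

Proposition \ref{prop:dual} for $F=\omega_\fX$ gives the following.

\begin{thm}\label{thm:pure}
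Suppose that $\fX$ is smooth, that $X$ is proper, and that the conditions of Theorem \ref{thm:W} hold. Then $M(\fX)$ is a direct summand of $P\otimes M(B\GL_n)$ for some $n$ and some Chow motive $P$ over $k$.
\end{thm}

\begin{cor}\label{cor:linear}
Suppose that the automorphism group of each field-valued point of $\fX$ is the unit group of a finite-dimensional algebra. Then $h$ preserves weights over $\bZ$. In particular, the conclusion of Theorem \ref{thm:pure} holds over $\bZ$ for the stacks of semistable objects, with fixed numerical invariants, of the following kinds:
\begin{enumerate}[label={\upshape(\Alph*)}]
\item vector bundles on a smooth projective curve;
\item torsion-free sheaves on a polarized del Pezzo surface;
\item representations of a quiver without oriented cycles.
\end{enumerate}
\end{cor}

\begin{proof}
A homomorphism from a diagonalizable group $A$ to the units of an algebra has the form $a\mapsto\sum_\alpha\alpha(a)e_\alpha$, where the $e_\alpha$ are orthogonal idempotents with sum $1$. It factors through the split torus $\prod_\alpha\bG_me_\alpha$, so \ref{d} holds. The listed stacks are smooth and have proper good moduli spaces.
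\end{proof}

\begin{cor}
Let $G$ be a split connected reductive group. Then $BG\to\Spec k$ preserves weights over $\Lambda$ if and only if the torsion primes of $G$ are invertible in $\Lambda$.
\end{cor}

\begin{proof}
If $p$ is not a torsion prime, then by Grothendieck's theorem every $G$-torsor over a field splits over an extension of degree prime to $p$ (see \cite[\S1]{Tot}). Some place of this extension above $R$ has local degree prime to $p$, which gives \ref{c}. If $p$ is a torsion prime, then $G_{\overline k}$ has an elementary abelian $p$-subgroup lying in no torus \cite{Ste}. So \ref{d} fails at $p$.
\end{proof}

\begin{rmk}
Geometric points do not suffice in \ref{d}, even over $\bC$. Let $T$ be the norm one torus of the connected double cover of $X=\bG_m$, and let $\fX=B_XT$. All geometric stabilizers are $\bG_m$. Over the function field, however, $T$ contains $\mu_2$ and stays anisotropic over every extension of odd degree. So $h$ preserves weights only if $2$ is invertible in $\Lambda$.
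\end{rmk}

\subsection{Kirwan surjectivity}

The relation between purity and Kirwan surjectivity is discussed in \cite[\S5.1]{Kin} for rational cohomology. Chow weights give a splitting with $\Lambda$-coefficients.

\begin{thm}
Let $\fX$ be as in Theorem \ref{thm:pure}, and suppose that it is open in a smooth stack $\fY$ with affine stabilizers. Then $M(\fX)\to M(\fY)$ is split injective. Hence restriction from $\fY$ to $\fX$ is split surjective on motivic cohomology with $\Lambda$-coefficients in every bidegree. For $k=\bC$, the same holds for singular cohomology with $\Lambda$-coefficients.
\end{thm}

\begin{proof}
The cone $C$ of $M(\fX)\to M(\fY)$ is the $!$-direct image of the $*$-restriction of $\omega_\fY$ to $\fY\setminus\fX$. It has weights $\leq0$ by Lemma \ref{lem:upper}. Since $M(\fX)$ has weights $\geq0$, the boundary map $C\to M(\fX)[1]$ vanishes. The last assertion follows by Betti realization.
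\end{proof}

\end{document}
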